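\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand\FF{\mathbb{F}_2}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cO{\mathcal{O}}
\newcommand\CH{\operatorname{CH}}
\newcommand\Pf{\operatorname{Pf}}
\newcommand\pf[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[The growth of Pfister numbers]{The growth of $3$-fold Pfister numbers\\ up to extensions of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $n$-dimensional quadratic form in $I^3$, over any field of characteristic different from $2$, becomes a sum of $O(2^{n/4})$ $3$-fold Pfister forms over an extension of odd degree. This matches the lower bound of Brosnan, Reichstein and Vistoli up to a constant factor.
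\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field of characteristic $\ne 2$, with Witt ring $W(K)$ and fundamental ideal $I(K)$. We write $\pf{x_1,\dots,x_a}$ for the Pfister form $\bigotimes_i\langle 1,-x_i\rangle$. We say that a quadratic form is a \emph{sum of $r$ Pfister forms} if its Witt class is $\pm\pi_1\pm\dots\pm\pi_r$ for Pfister forms $\pi_i$. Every $q\in I^3(K)$ is a sum of $3$-fold Pfister forms, but the number of terms may have to be exponential in $n=\dim q$. Indeed, Brosnan, Reichstein and Vistoli \cite[Theorem~1.1]{brv} showed that for every even $n$ there is an $n$-dimensional form $q\in I^3(K)$, over a suitable extension $K$ of any given field of characteristic $\neq 2$, which requires at least
\begin{equation}\label{e.brv}
\frac{2^{(n+4)/4}-n-2}{7}
\end{equation}
terms over every extension of $K$ of odd degree.

They deduce this from the essential dimension of $\mathbf{Spin}_n$, which has order $2^{n/2}$. A square root is lost along the way, and one may ask whether the loss is necessary. The following theorem shows that it is, and turns their estimate into an exact order of growth.

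\begin{theorem}\label{t.main}
There is an absolute constant $C$ with the following property. For every field $K$ of characteristic $\ne2$ and every $n$-dimensional quadratic form $q\in I^3(K)$, there is a field extension $L/K$ of odd degree such that $q_L$ is a sum of at most
\[ C\cdot 2^{n/4} \]
$3$-fold Pfister forms over $L$.
\end{theorem}

The field $L$ is built from residue fields of points on finite quotients of products of orthogonal Grassmannians. A characteristic number forces these points to exist. The varieties have dimension of order $2^{n/2}$, but the quadratic forms defining them have total rank only $O(2^{n/4})$. They are encoded by combinatorial objects which we call networks, and the main work is the construction of a suitable network in Section~\ref{s.construction}. All constants implied by $O(\,\cdot\,)$ are absolute.

\section{Networks}\label{s.networks}

For a finite-dimensional $\FF$-vector space $T$, let $S(T)$ be the polynomial ring $\operatorname{Sym}(T^*)$. A \emph{system} consists of such a space $T$, a subspace $T_0$, and a finite set of \emph{vertices}. A vertex $v$ is a list of $2l_v\ge4$ elements of $T^*$ with sum zero, called its \emph{legs}. Repeated legs and zero legs are allowed. We require that
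\[ \dim T_0=\sum_v(l_v-1). \]
The \emph{depth} of the system is $d=\sum_v\binom{l_v}{2}$. A system can be restricted to any subspace of $T$ containing $T_0$.

Let $\Gamma_v$ be the space of vectors of even weight in $\FF^{2l_v}$, modulo $(1,\dots,1)$. The legs define a linear map $T\to\Gamma=\prod_v\Gamma_v$. We call the system \emph{full} if this map is onto. Every system $T$ is a restriction of a full system $T^+$ with the same $T_0$: add a new coordinate to each leg, subject only to the condition that the new coordinates at each vertex have sum zero.

A \emph{matching} $M$ is a partition of the legs of each vertex into pairs, called \emph{edges}. Let $T_M\subseteq T$ be the subspace on which the two legs of every edge agree. Its codimension is at most $\dim T_0$, with equality if the system is full. Write $z_e\in T_M^*$ for the common restriction of the legs of an edge $e$, and put
\[ e_M=\prod_v\ \prod_{\{e,e'\}}(z_e+z_{e'}), \]
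where $\{e,e'\}$ runs over the pairs of distinct edges at $v$. In a full system $e_M\neq0$. We call $M$ \emph{transversal} if $T_M\cap T_0=0$. In this case $T=T_0\oplus T_M$, and we identify $S(T_M)$ with $S(T/T_0)$.

A system gives rise to varieties as follows. Let $K$ be a field of characteristic $\ne2$. For each $v$ choose a diagonal form of dimension $2l_v$ over $K$ with trivial signed discriminant. Let $Z_v$ be one of the two components of its variety of $l_v$-dimensional totally isotropic subspaces. An element $t\in T$ acts on the underlying vector space, multiplying the coordinate indexed by a leg $z$ by $(-1)^{z(t)}$. Put
\[ Z=\prod_vZ_v,\qquad X=Z/T_0. \]
These are projective varieties of dimension $d$. Given a subspace $T_1\subseteq T_0$, let $Z^0\subseteq Z$ be the open subset of points whose stabilizer in $T_0$ lies in $T_1$, and let $X^0=Z^0/T_0$. Then $Z^0/T_1\to X^0$ is a torsor under $T_0/T_1$, so every $\chi\in(T/T_1)^*$ defines a line bundle on $X^0$. Taking first Chern classes, we obtain a class $h\cap[X^0]\in\CH(X^0)/2$ for every $h\in S(T/T_1)$.

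\begin{lemma}\label{l.local}
{\upshape(a)} There is a unique way to attach to every system an $S(T/T_0)$-linear map $\Phi\colon S(T)\to S(T/T_0)$ of degree $-d$, compatibly with restriction, so that for full systems
\begin{equation}\label{e.Phi}
\Phi(h)=\sum_{M\text{ transversal}}\frac{h|_{T_M}}{e_M}.
\end{equation}

{\upshape(b)} Suppose that $h\in S(T/T_1)$ is homogeneous of degree $d$ and $\Phi(h)=1$. Then $h\cap[X^0]$ is the restriction of a zero-cycle of odd degree on $X$.
\end{lemma}

\begin{proof}
This is a mod $2$ form of the localization formula of \cite{eg2}. We use the equivariant Chow groups of \cite{eg1} for $H=T/T_0$, and recall that $\CH(BH)/2=S(H)$. Assume first that the system is full and that $K$ is algebraically closed.

Let $U=(U_v)\in Z$ have stabilizer $\Lambda\subseteq T$. Then $U_v$ is the sum of its intersections with the weight spaces of $\Lambda$. These spaces are non-degenerate, so each has even dimension. Hence $\Lambda\subseteq T_M$ for some matching $M$. If the image of $U$ in $X$ is fixed by $H$, then $T=T_0+\Lambda$, so $M$ is transversal and $\Lambda=T_M$. The weight spaces are then the planes spanned by the edges of $M$, and $U_v$ is a sum of isotropic lines, one in each plane. Conversely, for a transversal $M$ the points of $Z$ of this shape form one $T$-orbit with stabilizer $T_M$, hence one free $T_0$-orbit. Thus the $H$-fixed points of $X$ are smooth points $x_M\in X^0$, indexed by the transversal matchings. The tangent space at $x_M$ is $\bigoplus_v\bigwedge^2U_v^*$, with top Chern class $e_M$.

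If $H$ acts without fixed points on a quasi-projective scheme $Y$, then some product of non-zero characters kills $\CH^H(Y)/2$. Indeed, some non-empty invariant open subset of $Y_{\rm red}$ carries an invertible semi-invariant function of non-zero weight. That weight kills the equivariant Chow group of this subset, and the claim follows by Noetherian induction.

Our line bundles on $X^0$ are $H$-equivariant. Extend the equivariant class $h\cap[X^0]$ to $\xi\in\CH^H(X)/2$. By the previous paragraph, $e\xi=\sum_Mh_M[x_M]$ for some $h_M\in S(H)$ and $0\ne e\in S(H)$. Restricting to $x_M$ gives $e\cdot h|_{T_M}=h_Me_M$. So the push-forward of $\xi$ to a point is the right hand side of \eqref{e.Phi}. Taking $T_1=0$, we see that this sum is a polynomial for every $h\in S(T)$.

Formula \eqref{e.Phi} is compatible, term by term, with restriction from one full system to another. Part (a) follows: define $\Phi$ for a general $T$ by restriction from $T^+$. For (b), replace $T$ by $T^+$ and choose the extension $\xi$ over $K$. Its underlying zero-cycle extends $h\cap[X^0]$, and its degree, computed over $\overline K$, is $\Phi(h)$ modulo $2$.
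\end{proof}

Now fix $m\ge3$, and let $E=\FF^{2m}$, with coordinates $a_1,\dots,a_m,b_1,\dots,b_m$. A \emph{network} $N$ is a system together with an identification $T/T_0=E$ and a linear map $o\colon T\to E$, called the \emph{output}. We regard $a_i,b_i$ as elements of $T^*$, and we write $\hat a_i,\hat b_i\in T^*$ for the components of $o$. A network acts on $S(E)$ by
\[ N(f)=\Phi(f\circ o). \]

In the group ring $\FF[T^*]$ put $\pf{\alpha_1,\dots,\alpha_k}=\prod_i(1+[\alpha_i])$. Then $\pf{\alpha,\alpha}=0$ and
\begin{equation}\label{e.bilinear}
\pf{\alpha+\alpha',\beta}=\pf{\alpha,\beta}+\pf{\alpha',\beta}+\pf{\alpha,\alpha',\beta}.
\end{equation}
We say that $N$ has \emph{size at most $r$} if it has at most $r$ legs and
\begin{equation}\label{e.size}
\sum_{i=1}^m\pf{a_i,b_i}+\sum_{i=1}^m\pf{\hat a_i,\hat b_i}+\sum_{z\text{ a leg}}[z]
\end{equation}
is a sum of at most $r$ elements of the form $\pf{\alpha,\beta,\gamma}$. We will bound sizes by counting applications of \eqref{e.bilinear}.

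\begin{lemma}\label{l.compose}
Given networks $N_1,N_2$ of sizes at most $r_1,r_2$, there is a network $N$ of size at most $r_1+r_2$ such that $N(f)=N_1(N_2(f))$ for all $f$.
\end{lemma}

\begin{proof}
Let $T$ consist of the pairs $(t_1,t_2)$ such that the output of $t_1$ is the class of $t_2$ in $E$. Use the vertices of both networks, the projection to $E$ of the first, and the output of the second. The sums \eqref{e.size} add up. The equations of a matching $(M_1,M_2)$ on $T_0$ are block triangular, with square diagonal blocks, so it is transversal if and only if $M_1$ and $M_2$ are. Now pass to $T^+$ and sum \eqref{e.Phi} first over $M_2$, then over $M_1$.
\end{proof}

We write $\{\alpha,\beta\}$ for the vertex $(0,\alpha,\beta,\alpha+\beta)$. It contributes $\pf{\alpha,\beta}$ to \eqref{e.size}. Its three matchings impose the equations
\begin{equation}\label{e.three}
\beta=\alpha,\qquad\beta=0,\qquad\alpha=0,
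\end{equation}
and contribute the factors $\alpha$, $\alpha$ and $\beta$ to $e_M$, respectively.

For $f\in S(E)$, let $\bar f\in\FF[a_1,\dots,a_m]$ be obtained by setting every $b_i$ equal to $0$. The following operators on $\FF[a_1,\dots,a_m]$ will be called \emph{elementary}: invertible linear changes of variables, the derivative $\partial/\partial a_1$, and the divided difference
\[ Dg=\frac{g(a_1+a_2,a_2,\dots,a_m)+g(a_1,\dots,a_m)}{a_2}. \]

\begin{lemma}\label{l.elementary}
Let $\Theta$ be a composite of $k$ elementary operators. There are networks $N_j$, each of size $O(km^2)$, such that $\Theta\bar f=\sum_j\overline{N_j(f)}$ for all $f$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.compose} we may assume $k=1$. For a change of variables, take $T=E$ with no vertices, and let $o$ act on the $a_i$ as prescribed and on the $b_i$ contragrediently. This map is a product of $O(m^2)$ maps $a_i\mapsto a_i+a_j$, $b_j\mapsto b_j+b_i$, each of size $O(1)$.

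In the other two cases let $T=E\times\FF$, with extra coordinate $\beta$. We list only the output coordinates that change. The vertex $\{b_1,\beta\}$ with $\hat a_1=a_1+\beta$ gives
\[ N(f)=\bigl(f(a_1+b_1,a_2,\dots)+f\bigr)/b_1, \]
so $\overline{N(f)}=\partial\bar f/\partial a_1$. For $\epsilon\in\FF$, let $N_\epsilon$ have the vertex $\{a_2+\epsilon b_1,\beta\}$, with $\hat a_1=a_1+\epsilon\beta$ and $\hat b_2=b_2+\beta+a_2$. Only the first two matchings in \eqref{e.three} are transversal. At $b=0$ the first contributes $\bar f(a_1+\epsilon a_2,a_2,\dots)/a_2$, and the contribution of the second does not depend on $\epsilon$. Hence $\overline{N_0(f)}+\overline{N_1(f)}=D\bar f$. All these networks have size $O(1)$ by \eqref{e.bilinear}.
\end{proof}

\section{Deep networks of small size}\label{s.construction}

For an $m$-dimensional subspace $V\subseteq E^*$, let $P_V$ be the component of degree $2^{m-1}$ of $\prod_{\chi\in V}(1+\chi)$. Put
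\[ V_1=\operatorname{span}(a_1,a_2,\dots,a_m),\quad V_2=\operatorname{span}(b_1,a_2,\dots,a_m),\quad P=P_{V_1}+P_{V_2}. \]
This section is devoted to the following theorem.

\begin{theorem}\label{t.network}
There is a network $N$ of depth $2^{m-1}$ and size $O(2^{m/2})$ such that $N(P)=1$.
\end{theorem}

We will lower the degree of $P$ in stages, keeping its restriction to $b=0$ non-zero. Each stage uses a vertex with $2l$ legs to lower the degree by about $l^2/2$. The difficulty is to prevent the many terms of \eqref{e.Phi} from cancelling.

Let $A=\operatorname{span}(a_3,\dots,a_m)$. For $\lambda\in A$, let $\lambda^{(i)}\in\FF$ denote the coefficient of $a_i$ in $\lambda$. We will often use Lucas' theorem: $\binom ij$ is odd if and only if every binary digit of $j$ is a binary digit of $i$. Here the \emph{digits} of an integer are the powers of $2$ in its binary expansion.

\begin{lemma}\label{l.hermite}
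Let $F\in\FF[a_1,\dots,a_m][\theta_1,\dots,\theta_k]$ be non-zero, of degree $<2^{m-1}$ in each $\theta_j$. Then there are $\nu_j\in\{0,1\}$ and $\lambda_j\in A$ such that $\prod_j(\partial/\partial\theta_j)^{\nu_j}F$ does not vanish at $\theta_1=\lambda_1,\dots,\theta_k=\lambda_k$.
\end{lemma}

\begin{proof}
A non-zero polynomial in one variable of degree $<2|A|$, over an integral domain containing $A$, cannot have a double root at every element of $A$. Apply this to one variable at a time.
\end{proof}

\begin{lemma}\label{l.prepare}
Let $g\in\FF[a_1,\dots,a_m]$ be non-zero and homogeneous of degree $\delta$, where $8\le\delta<2^{m-1}$. There are a power of two $B>\delta/16$ and a composite $\Theta$ of $O(1)$ elementary operators such that $\Theta g$ has a monomial in which the exponents of $a_1$ and $a_2$ are both $B-1$.
\end{lemma}

\begin{proof}
By the Schwartz--Zippel lemma with multiplicities \cite{dkss}, the multiplicities of $g$ at the points of $\FF^m$ add up to at most $2^{m-1}\delta$. The multiplicity at the origin is $\delta$, so at some other point it is at most $\delta/2$. After a change of variables this point is $(1,0,\dots,0)$, and then $g$ has degree at least $\delta/2$ in $a_1$. Hence the coefficient in $g$ of some monomial in $a_3,\dots,a_m$ is a non-zero binary form $G(a_1,a_2)$ of degree at least $\delta/2$. Let $B_0$ be the power of two with $4B_0\le\deg G<8B_0$.

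The coefficients of $G(a_1+\theta_1,a_2+\theta_2)$ with respect to $\theta_1,\theta_2$ are the Hasse derivatives of $G$. Reduce the exponents of the monomials of $G$ modulo $2B_0$, and choose a resulting pair $(i,j)$ with $i+j$ maximal. By Lucas' theorem, the derivative of order $(i,j)$ is a non-zero form in $a_1^{2B_0},a_2^{2B_0}$. Its degree is positive. Among its non-zero Hasse derivatives of positive degree choose one of least degree. This is an additive form, so it equals $\ell^{2B}$ for a non-zero linear form $\ell$ and a power of two $B\ge B_0$. It is also a Hasse derivative of $G$.

Let $\Theta_0$ consist of a change of the variables $a_1,a_2$ taking $\ell$ to $a_1$, then $D$, then the interchange of $a_1$ and $a_2$, then $D$ again. We have
\[ \Theta_0(\ell^{2B})=D(a_1^{2B-1})=\sum_{i+j=2B-2}a_1^ia_2^j. \]
So the coefficient of $(a_1a_2)^{B-1}$ in $\Theta_0\bigl(g(a_1+\theta_1,a_2+\theta_2,a_3,\dots,a_m)\bigr)$ is a non-zero polynomial in $\theta_1,\theta_2,a_3,\dots,a_m$. Apply Lemma~\ref{l.hermite} to it. Differentiating in $\theta_i$ amounts to replacing $g$ by $\partial g/\partial a_i$, and setting $\theta_i=\lambda_i\in A$ amounts to a linear change of variables in $g$. This gives $\Theta$.
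\end{proof}

We next introduce two operations on polynomials over an $\FF$-algebra. Each replaces the displayed variables by new ones and leaves the others alone. \emph{Polarization} is
\[ G(y)\longmapsto\sum_{\eta\in\FF^k}G(\eta_1y_1+\dots+\eta_ky_k). \]
It kills $y^i$ if $i$ has fewer than $k$ digits. If $i$ has exactly $k$ digits, it sends $y^i$ to the sum of the $k!$ monomials whose exponents are these digits. \emph{Division} is
\[ G(y,y')\longmapsto\frac1x\sum_{\epsilon,\epsilon'\in\FF}G(\epsilon x,\epsilon'x). \]
It sends $y^iy'^j$ to $x^{i+j-1}$ if $i,j>0$, and to $0$ otherwise.

\begin{lemma}\label{l.spread}
Let $l\ge2$ be a power of two and $R=16l$. There is a sequence of polarizations and divisions, starting from two variables $u_1,u_2$ and involving $O(l)$ variables in all, with the following properties.

{\upshape(a)} It ends with $l-1$ divisions, whose new variables $x_1,\dots,x_{l-1}$ are not operated on.

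{\upshape(b)} A certain monomial occurs in the image of every $G(u_1,u_2)$ with the same coefficient as $(u_1u_2)^{R-1}$ has in $G$.
\end{lemma}

\begin{proof}
Let $\kappa=\log_2R$. Begin by polarizing each of $u_1,u_2$ into $\kappa$ variables. This kills all monomials of degree $2R-2$ except $(u_1u_2)^{R-1}$. As the operations are homogeneous, it remains to continue the sequence so that the image $J$ of this monomial stays non-zero.

At present $J$ is a non-zero form in $w=2\kappa$ variables, and
\begin{itemize}
\item in every monomial of $J$, each of the $w$ exponents is one of $1,2,4,\dots,R/2$;
\item $\deg J\ge2R-w$.
\end{itemize}
Suppose that these conditions hold and that $w<2l+\kappa$. Then $3w<R$, so $\deg J>R+2w$. Hence any given monomial of $J$ has two equal exponents $2^j\ge4$. Apply division to the corresponding variables. Since $2^{j+1}$ is a sum of two powers of two in only one way, the result contains a monomial in which $x$ has exponent $2^{j+1}-1$. Let $k\ge j+1\ge3$ be the largest number of digits of an exponent of $x$ in the result, and polarize $x$ into $k$ variables. The new form is non-zero, the number of variables has grown by $k-2\geq 1$, and the degree has dropped by $1$. All exponents of $x$ were less than $R$, so both conditions persist.

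Repeat this until $w\ge2l+\kappa$, which uses $O(l)$ variables. The exponents of a monomial of $J$ take at most $\kappa$ values, so they contain $l-1$ disjoint pairs of equal exponents. Apply division to these pairs. As before, the chosen monomial does not cancel.
\end{proof}

\begin{proposition}\label{p.block}
Let $l\ge2$ be a power of two, and let $f\in S(E)$ be homogeneous of degree $<2^{m-1}$. Suppose that $\bar f$ has a monomial in which the exponents of $a_1$ and $a_2$ are both $\equiv-1\pmod{32l^2}$. Then there is a network $N$ of depth at least $\binom l2$ and size $O(l+2^{m/3})$ such that $\overline{N(f)}\ne0$.
\end{proposition}

\begin{proof}
Put $Q=2l$ and $R=16l$. The hypotheses imply $l\le|A|$, so we may fix distinct elements $\mu_1,\dots,\mu_l\in A$.

\smallskip\noindent\emph{Step 1: a non-zero polynomial.}
Modify the sequence of Lemma~\ref{l.spread} as follows. After each of the last $l-1$ divisions substitute $x_k=s_k+\theta$. After every other division substitute $x=y+\theta$, where $y$ takes over the role of $x$ in the rest of the sequence. Each time $\theta$ is a new variable. We call all variables present at the end, other than $s_1,\dots,s_{l-1}$, \emph{parameters}, and use the letter $\theta$ for any of them. Apply the modified sequence to
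\begin{equation}\label{e.start}
f(a_1+u_1,a_2+u_2,a_3,\dots,a_m,0,0,b_3,\dots,b_m),
\end{equation}
and then substitute $b_i=\sum_{k<l}(\mu_k+\mu_{k+1})^{(i)}s_k$ for $i\ge3$. Call the result $\Psi(a,s,\theta)$.

We claim that there is a polynomial $G$ in $a_3,\dots,a_m$ and $s$, non-zero at $s=0$, such that each of the polynomials
\begin{equation}\label{e.coefficients}
s_1^{j_1}\cdots s_{l-1}^{j_{l-1}}G\qquad(0\le j_k<Q)
\end{equation}
is a coefficient of $\Psi$ with respect to $a_1,a_2$ and the parameters.

Let $i_1,i_2$ be the exponents in the hypothesis, and take the coefficient of $a_1^{i_1-Q(R-1)}a_2^{i_2-Q(R-1)}$ in \eqref{e.start}. Both exponents are $\equiv-1\pmod Q$. By Lucas' theorem this coefficient has the form $G_0(u_1^Q,u_2^Q)$, and the coefficient of $(u_1u_2)^{R-1}$ in $G_0$ is non-zero at $b=0$. Polarization commutes with the substitution of $Q$th powers for the variables. If division sends $J(y,y')$ to $J'(x)$, then it sends $J(y^Q,y'^Q)$ to $x^{Q-1}J'(x^Q)$. After the substitution $x=y+\theta$, the coefficient of $\theta^{Q-1-j+Qe}$, for $0\le j<Q$, is
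\[ y^j\cdot(\partial^{(e)}J')(y^Q), \]
where $\partial^{(e)}$ is the Hasse derivative. Take $j=e=0$ in all but the last $l-1$ divisions. In the $k$th of the last ones take $j=j_k$, and let $e$ be the exponent of $x_k$ in the monomial of Lemma~\ref{l.spread}(b). For each remaining parameter $\theta$ take the coefficient of $\theta^{Qe}$, where $e$ is its exponent in that monomial. We obtain \eqref{e.coefficients}, with $G$ independent of the $j_k$. Since $s=0$ implies $b=0$, Lemma~\ref{l.spread}(b) shows that $G|_{s=0}\ne0$. This proves the claim.

Put $s_0=s_l=0$. Consider the system with coordinates $a,\theta,c_1,\dots,c_l,s$, where $T_0$ is the space of the $s_k$, and with one vertex, whose legs are
\begin{equation}\label{e.big}
z_k=c_k+s_{k-1},\qquad z_k'=c_k+s_k\qquad(1\le k\le l).
\end{equation}
This system is full. Denote its map $\Phi$ by $\Phi_0$, and define
\[ F(a,\theta)=\Phi_0(\Psi)\big|_{c=\mu}. \]
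We show that $F\ne0$. The polynomial $p=\prod_{i<j}(z_i+z_j)(z_i+z_j')$ vanishes on $T_M$ unless $M$ pairs $z_1$ with $z_1'$, then $z_2$ with $z_2'$, and so on. This one matching is transversal, with equations $s=0$ and $e_M=\prod_{i<j}(c_i+c_j)$. Therefore
\[ \Phi_0(pG)\big|_{c=\mu}=\prod_{i<j}(\mu_i+\mu_j)\cdot G|_{s=0}\ne0. \]
The degree of $p$ in each $s_k$ is less than $2l=Q$. So $pG$ is a combination of the polynomials \eqref{e.coefficients}, with coefficients in $\FF[c]$. By the linearity of $\Phi_0$, some coefficient of $F$ with respect to $a_1,a_2,\theta$ is non-zero.

As $\deg F\le\deg f<2^{m-1}$, Lemma~\ref{l.hermite} provides $\nu_\theta\in\{0,1\}$ and $\lambda_\theta\in A$ such that
\begin{equation}\label{e.target}
F_0=\Bigl(\prod_\theta(\partial/\partial\theta)^{\nu_\theta}F\Bigr)\Big|_{\theta=\lambda_\theta}\ne0.
\end{equation}

\smallskip\noindent\emph{Step 2: the networks.}
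Choose a vector $\eta$ for each polarization and a pair $\epsilon,\epsilon'$ for each division. To every such choice we attach a network $N$. Its space $T$ has the coordinates $a_i,b_i$ and the following coordinates on $T_0$: the $s_k$, one coordinate $\beta$ for each division, and one coordinate $\beta_\theta$ for each parameter with $\nu_\theta=1$.

Each variable $y$ of the modified sequence receives a \emph{value} in $T^*$, again denoted by $y$, and a \emph{dual} $y^*\in T^*$. Values are defined from the end of the sequence backwards. The value of $s_k$ is the coordinate $s_k$. The value of $\theta$ is $\lambda_\theta$ if $\nu_\theta=0$, and $\lambda_\theta+\beta_\theta$ if $\nu_\theta=1$. Duals are defined from the beginning, with $u_1^*=b_1$ and $u_2^*=b_2$. The recursive rules are
\begin{align*}
&y=\textstyle\sum_i\eta_iy_i,&&y_i^*=\eta_iy^*&&\text{for a polarization,}\\
&x=y+\theta,&&y^*=\theta^*=x^*&&\text{for a substitution,}\\
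&y=\epsilon\beta,\quad y'=\epsilon'x,&&x^*=\beta+x+\epsilon'y'^*&&\text{for a division.}
\end{align*}
The second rule includes the case $y=s_k$. The vertices are
\begin{itemize}
\item $\{x+\epsilon y^*,\beta\}$, for each division;
\item $\{\theta^*,\beta_\theta\}$, for each parameter with $\nu_\theta=1$;
\item the vertex \eqref{e.big}, with $c_k=\mu_k+s_1^*+\dots+s_{k-1}^*$.
\end{itemize}
The output is given by $\hat a_i=a_i+u_i$ and $\hat b_i=b_i$ for $i=1,2$, and by
\[ \hat a_i=a_i,\qquad\hat b_i=b_i+\sum_\theta\lambda_\theta^{(i)}\theta^*+\sum_{k<l}(\mu_k+\mu_{k+1})^{(i)}s_k\qquad(i\ge3). \]
The dimension of $T_0$ is as required, and the depth is at least $\binom l2$.

\smallskip\noindent\emph{Step 3: the size.}
There are $O(l)$ legs. We reduce \eqref{e.size} to zero by means of \eqref{e.bilinear}, discarding the $3$-fold terms. The terms with $i=1,2$ reduce to $\pf{u_1,u_1^*}+\pf{u_2,u_2^*}$. For a polarization, $\pf{y,y^*}$ reduces to $\sum_i\pf{y_i,y_i^*}$, and similarly for a substitution. For a division,
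\[ \pf{y,y^*}+\pf{y',y'^*}+\pf{x+\epsilon y^*,\beta} \]
reduces to $\pf{x,x^*}$. The term $\pf{\theta,\theta^*}$, together with the vertex of $\theta$ if there is one, reduces to $\pf{\lambda_\theta,\theta^*}$. Finally, the legs \eqref{e.big} contribute exactly
\[ \sum_{k<l}\bigl(\pf{c_k,s_k}+\pf{c_{k+1},s_k}\bigr), \]
and $c_k+c_{k+1}=\mu_k+\mu_{k+1}+s_k^*$. So after $O(l+m)$ steps we are left with
\[ \sum_\theta\pf{\lambda_\theta,\theta^*}+\sum_{k<l}\pf{\mu_k+\mu_{k+1},s_k}+\sum_{i\ge3}\pf{a_i,b_i+\hat b_i}. \]

The first two sums have $O(l)$ terms, with first entries in $A$. Divide $a_3,\dots,a_m$ into three groups of at most $m/3$ variables, split each first entry into three parts accordingly, and merge the terms with equal first entries. This takes $O(l)$ steps. For a group of $j$ variables there are now at most $2^j$ terms. In $O(2^j)$ steps we can split off one variable from all first entries and merge again, which leaves one term for that variable and a group of $j-1$ variables. Thus $O(2^{m/3})$ further steps turn the first two sums into the third. Hence $N$ has size $O(l+2^{m/3})$.

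\smallskip\noindent\emph{Step 4: the action on $f$.}
We show that
\begin{equation}\label{e.sum}
\sum_N\overline{N(f)}=F_0,
\end{equation}
where the sum is over all choices in Step 2. By \eqref{e.target}, this will finish the proof.

Restrict each system to $b=0$. Then enlarge it, without changing $T_0$, by independent new coordinates $\gamma$. One is added to the value of $x$ in each division, one to the first entry of each vertex $\{\theta^*,\beta_\theta\}$, and one to each $c_k$. All other defining formulas stay the same.

The enlarged system is full. To see this, prescribe the two entries of every vertex $\{\alpha,\beta\}$, and all $s_k$ and $c_k$. In a division, $y^*$ depends only on the $x$ and $\beta$ of earlier divisions. We can therefore choose the values $x$, in order, so that every $x+\epsilon y^*$ is as prescribed. The corresponding $\gamma$ can be chosen, in reverse order, to produce these values. The remaining $\gamma$ take care of the other vertices. By Lemma~\ref{l.local}(a), we may thus compute \eqref{e.sum} from formula \eqref{e.Phi}, setting $\gamma=0$ at the end. We obtain a sum over pairs $(N,M)$.

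Call a division \emph{regular} for $M$ if $M$ imposes the equation $\beta=x+\epsilon y^*$ at its vertex. We have $u_1^*=u_2^*=0$. If $y^*=y'^*=0$ on $T_M$ at a regular division, then $\beta=x$ and $x^*=0$ on $T_M$. Hence all duals defined before the first irregular division vanish on $T_M$.

Suppose that $M$ has an irregular division, and consider the first one. By \eqref{e.three}, its equation on $T_M$ is either $\beta=0$ or $x=0$. Let $N'$ be obtained from $N$ by changing $\epsilon$ at this division in the first case, and $\epsilon'$ in the second. At a point of $T_M$ this changes neither $y=\epsilon\beta$ nor $y'=\epsilon'x$, so all values are the same for $N$ and $N'$. Since $y^*=y'^*=0$ there, all duals, legs and outputs are the same as well. The argument is symmetric in $N$ and $N'$, so the two networks have the same subspace $T_M$. Thus $M$ is transversal for both or for neither, and the two terms are equal. The map $(N,M)\mapsto(N',M)$ is an involution without fixed points, so all such terms cancel.

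In the remaining terms every division is regular and every dual vanishes on $T_M$. A division then gives $(y,y')=(\epsilon x,\epsilon'x)$ and contributes the factor $1/x$. Summing over $\eta,\epsilon,\epsilon'$ therefore carries out the polarizations and divisions of Step 1. The vertex of a parameter has become $\{\gamma,\beta_\theta\}$. Its third matching is not transversal, and the other two give the difference quotient in $\theta$ between $\lambda_\theta$ and $\lambda_\theta+\gamma$. The coordinates $\beta$ and $\beta_\theta$ are now determined by $a$, $\gamma$ and $s$. So $M$ is transversal if and only if its part at the vertex \eqref{e.big} is transversal in the system of Step 1.

Consequently the total is obtained by applying $\Phi_0$, with $c_k=\mu_k+\gamma_k$, to a polynomial in $a,s,\gamma$. At $\gamma=0$ this polynomial is $\prod_\theta(\partial/\partial\theta)^{\nu_\theta}\Psi$, evaluated at $\theta=\lambda_\theta$. This proves \eqref{e.sum}.
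\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.network}]
The polynomial $\psi(x)=\prod_{\chi\in\operatorname{span}(a_2,\dots,a_m)}(x+\chi)$ is additive. At $b=0$ the products defining $P_{V_1}$ and $P_{V_2}$ become $\psi(1)(\psi(1)+\psi(a_1))$ and $\psi(1)^2$. Hence $\bar P=\psi(a_1)$. This is not invariant under $a_2\mapsto a_2+a_1$. By Lemma~\ref{l.elementary}, a network of size $O(m^2)$ takes $P$ to a form $f$ of degree $2^{m-1}-1$ with $\bar f\ne0$.

Now let $f$ be any form of degree $0<\delta<2^{m-1}$ with $\bar f\ne0$. Suppose first that $\delta\ge2^{11}$. Apply Lemma~\ref{l.prepare} to $\bar f$, and let $l$ be the largest power of two with $32l^2\le B$. Then $\delta/2^{11}<l^2\le\delta$; in particular $l\ge2$. By Lemma~\ref{l.elementary}, some network of size $O(m^2)$ takes $f$ to a form satisfying the hypothesis of Proposition~\ref{p.block}. That proposition then lowers the degree by at least $l^2/4$. Altogether, a network of size $O(\sqrt\delta+2^{m/3})$ lowers the degree to at most $(1-2^{-13})\delta$, keeping the restriction to $b=0$ non-zero.

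Suppose next that $\delta<2^{11}$. We may assume that $a_1$ occurs in $\bar f$. Then $\bar f(a_1+\theta,a_2,\dots)+\bar f$ is a non-zero polynomial of degree $<2^{m-1}$ in $\theta$, so it is non-zero at some element of $\operatorname{span}(a_2,\dots,a_m)$. After a change of variables, $D\bar f\ne0$. Thus a network of size $O(m^2)$ lowers the degree by one, again keeping the restriction non-zero.

We reach a non-zero constant after $O(m)$ steps of the first kind and $O(1)$ steps of the second. As the degrees decrease geometrically, the sizes add up to $O(2^{m/2}+m2^{m/3})=O(2^{m/2})$. Compose the networks by Lemma~\ref{l.compose}. The composite takes $P$ to $1$, so its depth is $\deg P=2^{m-1}$.
\end{proof}

\begin{remark}
Reducing a polynomial to a constant by divided differences is an idea of Demazure \cite{demazure}, developed for modular reflection groups by Kac and Peterson \cite{kp}. Used alone, it gives networks whose size is at least their depth. The saving in Theorem~\ref{t.network} comes from large vertices. It was suggested by Totaro's computation of the torsion index of the spin groups \cite{totaro}, in which the full dimension of the orthogonal Grassmannian plays a role. The grouping of variables in Step 3 is a device of Lupanov \cite{lupanov}.
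\end{remark}

\section{Pfister numbers}\label{s.pfister}

Let $k$ be a field of characteristic $\ne2$. As in \cite{brv}, let $\Pf_k(a,n)$ be the least $r$ such that every $n$-dimensional $q\in I^a(K)$, over every $K/k$, is a sum of at most $r$ $a$-fold Pfister forms. Define $\Pf_k^{\rm odd}(a,n)$ in the same way, but allow $K$ to be replaced by an extension of odd degree depending on $q$. Together with \eqref{e.brv}, Theorem~\ref{t.main} says that for all even $n$
\[ \frac{2^{(n+4)/4}-n-2}{7}\le\Pf_k^{\rm odd}(3,n)\le C\cdot2^{n/4}. \]

We need two lemmas to pass between quadratic forms and networks.

\begin{lemma}\label{l.reduce}
{\upshape(a)} A form $q\in I^2(K)$ of dimension $2m+2$ differs in $W(K)$ from some $\sum_{i=1}^m\pf{x_i,y_i}$ by a sum of $m$ $3$-fold Pfister forms.

{\upshape(b)} Suppose that a non-empty product of the elements $x_i,y_i$, with at most one factor for each $i$, is a square. Then $\sum_{i=1}^m\pf{x_i,y_i}$ differs from some $\sum_{i=1}^{m-1}\pf{x_i',y_i'}$ by a sum of at most $2m$ $3$-fold Pfister forms.
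\end{lemma}

\begin{proof}
(a) The identity $\langle x,y,z\rangle=x\pf{-xy,-xz}-\langle xyz\rangle$ and induction on $m$ express $q$ as a sum of $m$ forms $c\pf{x,y}=\pf{x,y}-\pf{c,x,y}$.

(b) After renaming, $x_1=x_2\cdots x_j$ modulo squares, for some $j\ge1$. Use the identity $\pf{xx',y}=\pf{x,y}+\pf{x',y}-\pf{x,x',y}$ to replace $\pf{x_1,y_1}$ by $\sum_{i=2}^j\pf{x_i,y_1}$, and then to replace each $\pf{x_i,y_1}+\pf{x_i,y_i}$ by $\pf{x_i,y_1y_i}$.
\end{proof}

If $-1$ is a square in $L$, a homomorphism $T^*\to L^*/L^{*2}$ induces a ring homomorphism $\FF[T^*]\to W(L)$, so \eqref{e.size} is directly a statement about quadratic forms. In general we have to insert signs.

\begin{lemma}\label{l.signs}
Let $N$ be a network of size at most $r$ which has a transversal matching. There are signs $\sigma_z$, one for each leg, and signs $\tau_i,\tau_i'$ $(1\le i\le m)$ with the following property. For every field $L$ of characteristic $\neq 2$ and every homomorphism $\rho\colon T^*\to L^*/L^{*2}$, the forms $\varphi_v(\rho)=\langle\sigma_z\rho(z)\rangle_{z\in v}$ have trivial signed discriminant, and
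\begin{equation}\label{e.witt}
\sum_i\pf{\rho(\hat a_i),\rho(\hat b_i)}-\sum_i\pf{\tau_i\rho(a_i),\tau_i'\rho(b_i)}+\sum_v\varphi_v(\rho)
\end{equation}
is a sum of $O(r+m)$ $3$-fold Pfister forms.
\end{lemma}

\begin{proof}
Start with any signs such that $\prod_{z\in v}\sigma_z=(-1)^{l_v}$ for each $v$. This gives the condition on discriminants. The expression \eqref{e.witt} is the image of an element $\zeta\in\ZZ[T^*]$, given by the same formula, whose reduction modulo $2$ is \eqref{e.size}. Hence
\[ \zeta=\pi_1+\dots+\pi_r+2\xi, \]
where each $\pi_j$ is a product of three elements $1-[\alpha]$, and $\xi$ is a sum of $O(r+m)$ terms $\pm[\alpha]$.

Evaluate elements of $\ZZ[T^*]$ at $t\in T$ by $[\alpha]\mapsto(-1)^{\alpha(t)}$. Then $\zeta(t)$ is divisible by $4$, so $\xi$ has an even number of terms. Moreover,
\[ u(t):=\zeta(t)/4\equiv\xi(t)/2\pmod2 \]
is an affine function $T\to\FF$. It vanishes identically if and only if the signed discriminant of $\xi$, formed in $\{\pm1\}\times T^*$, is trivial. In that case $\xi$ maps to a form in $I^2(L)$ of dimension $O(r+m)$. This is a sum of $O(r+m)$ $2$-fold Pfister forms, because $\Pf_k(2,n)\le n-2$ by \cite[Proposition~4.1]{brv}. Since $2=\pf{-1}$, it is enough to arrange that $u=0$.

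Changing the signs of two legs $z,z'$ of one vertex adds $z+z'$ to the linear part of $u$. Changing $\tau_i$ or $\tau_i'$ adds $b_i$ or $a_i$. These linear forms span $T^*$, because $T_0\cap T_M=0$ for a transversal $M$. So we may assume that $u$ is constant.

Consider the $t\in T$ such that $\sigma_z(-1)^{z(t)}=-\sigma_{z'}(-1)^{z'(t)}$ for every edge $\{z,z'\}$ of $M$. At each vertex one of these conditions follows from the others, and the rest are independent by transversality. So these $t$ form a coset of $T_M$, which we identify with $E=T/T_0$. On this coset the legs contribute nothing to $\zeta(t)$. Writing $\omega=\sum_ia_ib_i$, we find that
\[ \omega(o(t))=\omega(t+t_0)+u, \]
where $t_0\in E$ is determined by the signs $\tau_i,\tau_i'$. The affine map $o\colon E\to E$ therefore preserves the non-degenerate polar form of $\omega$, so it is bijective. As $\omega$ takes the value $0$ more often than the value $1$, we conclude that $u=0$.
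\end{proof}

\begin{remark}
Earlier work has concentrated on small dimensions and special fields. Parimala, Suresh and Tignol \cite{pst} showed that $\Pf_k(2,n)=n-2$. A $14$-dimensional form in $I^3$ is a sum of three scalar multiples of $3$-fold Pfister forms \cite{ht,ik}, while in dimension $16$ at least four may be needed \cite{karpenko}. Over the fields $\mathbb C((t_1))\cdots((t_s))$ the growth is polynomial. Raczek \cite{raczek} proved that $n^2/8$ $3$-fold Pfister forms suffice there (see also \cite{lorenz}), and Huang, Ofek and Reichstein \cite{hor} gave a lower bound of order $n^2/\log n$.
\end{remark}

\begin{remark}
We have not tried to optimize the constant $C$, and the value given by our proof is large. The extension of odd degree is essential to the method. Thus Theorem~\ref{t.main} determines the order of the quantity estimated in \cite[Theorem~1.1]{brv}, but it does not decide whether $\Pf_k(3,n)$ itself is $O(2^{n/4})$.
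\end{remark}

\section{Proof of Theorem~\ref{t.main}}

We now turn the identity $N(P)=1$ into a point of odd degree. The use of a characteristic number of a parameter variety for this purpose follows the pattern of Rost's work on the chain lemma \cite{rost}. The additivity argument in the proof below is a special case of the theory of Chern classes of direct images under covering maps \cite{fm}; we give it in full.

\begin{proposition}\label{p.step}
Let $K$ be an infinite field of characteristic $\ne2$, let $m\ge3$, and suppose that $q=\sum_{i=1}^m\pf{x_i,y_i}$ lies in $I^3(K)$. Then there is an extension $L/K$ of odd degree over which $q$ differs from some $\sum_{i=1}^{m-1}\pf{x_i',y_i'}$ by a sum of $O(2^{m/2})$ $3$-fold Pfister forms.
\end{proposition}

\begin{proof}
Let $N$ be the network of Theorem~\ref{t.network}, of depth $d=2^{m-1}$. It has a transversal matching, since $N(P)\ne0$. Choose signs as in Lemma~\ref{l.signs}, and a homomorphism $\rho_0\colon T^*\to K^*/K^{*2}$ with $\tau_i\rho_0(a_i)=x_i$ and $\tau_i'\rho_0(b_i)=y_i$.

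By a \emph{solution} over $L/K$ we mean a homomorphism $\rho\colon T^*\to L^*/L^{*2}$ which agrees with $\rho_0$ on the $a_i,b_i$ and makes every $\varphi_v(\rho)$ hyperbolic. For a solution, Lemma~\ref{l.signs} shows that
\[ q_\rho=\sum_i\pf{\rho(\hat a_i),\rho(\hat b_i)} \]
differs from $q_L$ by a sum of $O(2^{m/2})$ $3$-fold Pfister forms. In particular, $q_\rho\in I^3(L)$. Call $\chi\in E^*$ \emph{admissible} if it is non-zero and involves at most one of $a_i,b_i$ for each $i$. By Lemma~\ref{l.reduce}(b), it suffices to find a solution over an extension of odd degree with $\rho(\chi\circ o)=1$ for some admissible $\chi$. Assume that there is none.

Form $Z$ and $X=Z/T_0$ as in Section~\ref{s.networks}, using the forms $\varphi_v(\rho_0)$. Form $X^0$ using $T_1=T_0\cap\ker o$. Let $x\in X$ have residue field $L$. The reduced fiber of $Z$ over $x$ is a torsor under $T_0/\Lambda$, where $\Lambda$ is the stabilizer of its geometric points. Since $\Lambda$ is a direct summand, this torsor lifts to a $T_0$-torsor, that is, to a homomorphism $\rho_1\colon T_0^*\to L^*/L^{*2}$. The twist of $Z$ by any such lift has an $L$-point. Hence $\rho(\alpha)=\rho_0(\alpha)\rho_1(\alpha|_{T_0})$ is a solution over $L$.

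If $x\notin X^0$, then some $\hat a_i$ or $\hat b_i$ is non-zero on $\Lambda$, and we can choose the lift so that $\rho$ is trivial on it. By our assumption, all closed points of $X\setminus X^0$ have even degree. So $\deg\colon\CH_0(X^0)\to\ZZ/2$ is well defined, and Lemma~\ref{l.local}(b) gives
\begin{equation}\label{e.odd}
\deg\bigl((P\circ o)\cap[X^0]\bigr)=1.
\end{equation}
We will show that this degree is also $0$.

Push the torsor $Z^0/T_1\to X^0$ forward along $o$, and twist it by the constant $E$-torsor $\chi\mapsto\rho_0(\chi\circ o)$. We obtain an $E$-torsor over $X^0$ whose fiber at $x$ is $\chi\mapsto\rho(\chi\circ o)$. The double covers corresponding to $a_i$ and $b_i$ define a quaternion Azumaya algebra on $X^0$. Let $\mathcal A$ be the tensor product of these $m$ algebras. At the generic point its Brauer class is the Clifford invariant of a form $q_\rho\in I^3$, so it is trivial. Let $X'$ be the closure of a rational section of the Severi--Brauer scheme of $\mathcal A$. Then $X'\to X^0$ is projective and birational, and $\mathcal A_{X'}\cong\mathcal End(\mathcal S)$ for a vector bundle $\mathcal S$ of rank $2^m$.

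Let $V$ be $V_1$ or $V_2$. We claim that
\begin{equation}\label{e.chern}
\deg\bigl(c_d(\mathcal S)\cap[X']\bigr)=\deg\bigl((P_V\circ o)\cap[X^0]\bigr).
\end{equation}
Adding the two cases will contradict \eqref{e.odd}.

Put $X''=X'\times\mathbb P^d$. This is a quasi-projective variety of dimension $2^m$, proper over $X^0$. The characters in $V$ define a Galois \'etale cover $\pi\colon Y\to X''$ of degree $2^m$. If the fiber of $\pi$ over a closed point is disconnected, then some non-zero $\chi\in V$ is trivial on it. All such $\chi$ are admissible, so the point has even degree. For a line bundle $\mathcal M$ on $Y$ put
\[ \nu(\mathcal M)=\deg\bigl(c_{2^m}(\pi_*\mathcal M)\cap[X'']\bigr)\in\ZZ/2. \]

Let us show that $\nu(\mathcal M\otimes\mathcal M')=\nu(\mathcal M)+\nu(\mathcal M')$. Twisting by the square of a line bundle from $X''$ does not change $\nu$, so we may assume that $\pi_*\mathcal M$ and $\pi_*\mathcal M'$ are globally generated. Choose general sections $s$ of $\mathcal M$ and $s'$ of $\mathcal M'$. Vanishing of $s$ or of $s'$ at the points of a geometric fiber of $\pi$ imposes independent conditions. A dimension count then shows that $ss'$, as a section of $\pi_*(\mathcal M\otimes\mathcal M')$, has finitely many zeros, and that $s$ and $s'$ have no common zero in the fiber over any of them. The zeros of $ss'$ are therefore of three kinds:
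\begin{itemize}
\item zeros of the section $s$ of $\pi_*\mathcal M$, near which multiplication by $s'$ identifies $s$ with $ss'$;
\item zeros of the section $s'$ of $\pi_*\mathcal M'$, near which the same holds with $s$ and $s'$ interchanged;
\item points whose fiber is the disjoint union of the non-empty sets $\{s=0\}$ and $\{s'=0\}$.
\end{itemize}
Points of the third kind have even degree. Comparing localized top Chern classes \cite[\S14.1]{fulton} proves the additivity.

The \'etale algebra $\pi_*\cO_Y$ is the subalgebra of $\mathcal A_{X''}$ generated by one of the two standard quadratic subalgebras in each quaternion factor. It has rank $2^m$ and acts faithfully on every fiber of $\mathcal S$. Hence $\mathcal S_{X''}=\pi_*\mathcal M$ for a line bundle $\mathcal M$ on $Y$. We have $\nu(\mathcal M)=0$, because $\mathcal S$ comes from $X'$ and $\dim X'<2^m$. By additivity,
\[ \nu\bigl(\mathcal M\otimes\pi^*\cO(1)\bigr)=\nu\bigl(\pi^*\cO(1)\bigr). \]
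For a bundle $\mathcal F$ of rank $2^m$ on $X'$, the degree of $c_{2^m}(\mathcal F\otimes\cO(1))$ on $X''$ is the degree of $c_d(\mathcal F)$ on $X'$. So the left hand side is the degree of $c_d(\mathcal S)$. Since $\pi_*\cO_Y$ is the direct sum of the line bundles attached to the $\chi\circ o$ with $\chi\in V$, the right hand side is the degree of $(P_V\circ o)\cap[X^0]$. This proves \eqref{e.chern}, and the proposition follows.
\end{proof}

We can now finish the proof of Theorem~\ref{t.main}. If $K$ is finite or $n\le6$, then $q$ is hyperbolic. Otherwise write $n=2m+2$. By Lemma~\ref{l.reduce}(a), at the cost of $m$ $3$-fold Pfister forms we may replace $q$ by a form $\sum_{i=1}^m\pf{x_i,y_i}\in I^3(K)$. Apply Proposition~\ref{p.step} repeatedly, each time over the new field. After a tower of extensions of odd degree we are left with a form $\pf{x_1,y_1}+\pf{x_2,y_2}$ in $I^3$. Its two summands are the norm forms of isomorphic quaternion algebras, so it equals $\pf{-1,x_1,y_1}$. The total number of $3$-fold Pfister forms used is
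\[ m+1+\sum_{j=3}^mO(2^{j/2})=O(2^{m/2})=O(2^{n/4}), \]
as required. \qed

\end{document}
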